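\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\uA}{\underline{A}}
\newcommand{\uJ}{\underline{J}}
\newcommand{\LP}{\mathbf{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Maxwell-Klein-Gordon in critical Besov spaces]{Global regularity for the Maxwell-Klein-Gordon equation with small critical Besov norm, and ill-posedness in three dimensions}
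\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In dimensions $n\ge5$ we prove global well-posedness and global regularity for the Maxwell-Klein-Gordon equations in the Coulomb gauge, for data that are small in $\dot B^{n/2-1}_{2,\infty}\times\dot B^{n/2-2}_{2,\infty}$. This is the largest critical Besov space based on $L^2$. The critical Sobolev norm, which is small in the theorems of Rodnianski-Tao and Krieger-Sterbenz-Tataru, may be large or infinite. The main step is a dispersive estimate, with a small power loss, for connections that have no summability in frequency. We also show that critical well-posedness is false for $n=3$: there is norm inflation in $\dot H^{1/2}$, and even from $\dot B^{1/2}_{2,1}$ to $\dot B^{1/2}_{2,\infty}$.
\end{abstract}

\maketitle

\section{Introduction}

We work on $\R^{1+n}$ with the metric $\mathrm{diag}(-1,1,\dots,1)$. Greek indices run from $0$ to $n$ and Roman indices from $1$ to $n$. For a real one-form $A$ and a complex scalar field $\phi$, put
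\[
D_\alpha:=\partial_\alpha+iA_\alpha,\qquad F_{\alpha\beta}:=\partial_\alpha A_\beta-\partial_\beta A_\alpha,\qquad J_\alpha:=\Im(\phi\overline{D_\alpha\phi}).
\]
The \emph{Maxwell-Klein-Gordon equations} are
\[
\partial^\beta F_{\alpha\beta}=J_\alpha,\qquad D^\alpha D_\alpha\phi=0.
\]
They are invariant under $(A,\phi)\mapsto(A-df,e^{if}\phi)$. We remove this freedom by the \emph{Coulomb gauge} $\dv\uA=0$, where underlining denotes spatial components. In terms of $\pi:=D_0\phi$ and the Leray projection $\LP$, the system reads
\begin{equation}\label{mkg}
\begin{aligned}
\Delta A_0&=-\Im(\phi\bar\pi),&\qquad \partial_t\phi&=\pi-iA_0\phi,\\
\partial_t^2\uA&=\Delta\uA+\LP\uJ,&\partial_t\pi&=\Delta\phi-iA_0\pi+2i\uA\cdot\nabla\phi-|\uA|^2\phi .
\end{aligned}
\end{equation}
The remaining equation $\partial_t\nabla A_0=-(1-\LP)\uJ$ follows from $\partial^\alpha J_\alpha=0$. We write $\Phi=(A,\phi)$, and take
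\[
\Phi[t]:=\big((\uA,\phi)(t),\ (\partial_t\uA,\pi)(t)\big)
\]
as the Cauchy data. The only constraint on them, always assumed, is that $\uA$ and $\partial_t\uA$ be divergence free. Let
\[
\cH^s:=H^s\times H^{s-1},\qquad \cB^s_q:=\dot B^s_{2,q}\times\dot B^{s-1}_{2,q}.
\]
The scaling $\Phi\mapsto\lambda\Phi(\lambda t,\lambda x)$ singles out the regularity $s_c:=n/2-1$. The critical spaces $\cB^{s_c}_q$ increase with $q$, and $q=2$ gives the critical Sobolev space.

We recall what is known. For $n=3$, smooth solutions and finite energy solutions are global \cite{EM}, \cite{KM}. Local well-posedness holds for all $s>s_c=1/2$ \cite{MS}, and global well-posedness for $s>\sqrt3/2$ \cite{KRT}. At the critical regularity, Sterbenz \cite{St} treated small data with $q=1$ in high dimensions. Rodnianski and Tao \cite{RT} proved global regularity for $n\ge6$ under smallness with $q=2$. Krieger, Sterbenz and Tataru \cite{KST} proved small data global well-posedness with $q=2$ for $n=4$. They noted that their analysis carries over to $n=5$, and left open whether a similar result holds for $n=3$. Gavrus \cite{Ga} treated the massive equation for $n\geq4$. For $n=4$ the smallness was removed by Oh and Tataru \cite{OT} and by Krieger and L\"uhrmann \cite{KL}. For $n\ge5$, smallness with $q=2$ has remained, to our knowledge, the weakest condition on this scale known to give global regularity.

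Our first result reaches the end of the scale, $q=\infty$.

\begin{theorem}\label{main}
Let $n\ge5$ and $\sigma:=1/100$. If $\|\Phi[0]\|_{\cB^{s_c}_\infty}$ is smaller than a constant depending only on $n$, then \eqref{mkg} has a global solution with these data. It is unique among solutions that are small in the norm $S$ of Section \ref{sec:spaces}, and has the following properties.
\begin{itemize}
\item[(i)] $\sup_t\|\Phi[t]\|_{\cB^s_q}\les\|\Phi[0]\|_{\cB^s_q}$ for $s_c\le s\le s_c+3$ and $1\le q\le\infty$.
\item[(ii)] If $\Phi[0]\in\cH^s$ for some $s\ge s_c$, then $\Phi[\cdot]\in C(\R;\cH^s)$.
\item[(iii)] Two such solutions satisfy $\sup_t\|\Phi[t]-\Phi'[t]\|_{\cB^{s_c-\sigma}_\infty}\les\|\Phi[0]-\Phi'[0]\|_{\cB^{s_c-\sigma}_\infty}$.
\end{itemize}
\end{theorem}

Part (ii) contains the main theorem of \cite{RT}.\footnote{There the data include $\partial_t\phi$ and $A_0$ in place of $\pi$. One passes between the two conventions using $\pi=\partial_t\phi+iA_0\phi$, the elliptic equations for $A_0$, and standard product estimates such as \eqref{product}.} Since only the individual dyadic pieces need be small, the theorem applies to smooth data of arbitrarily large critical Sobolev norm. It also applies to small data that are invariant under scaling and smooth away from the origin. By uniqueness these give self-similar solutions, as in the work of Planchon \cite{Pl} on semilinear wave equations.

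One would like a theorem of this kind in every dimension $n\ge3$. Our second result shows that there is none for $n=3$, whatever the value of $q$. In particular, the question in \cite{KST} has a negative answer, and the range $s>1/2$ of \cite{MS} cannot be extended to the critical space.

\begin{theorem}\label{three}
Let $n=3$. For each $\eps>0$ there are data in $C_c^\infty$ and a time $0<t<\eps$ such that the corresponding smooth solution satisfies
\[
\|\Phi[0]\|_{\cB^{1/2}_1}+\|(A_0,\partial_tA_0)(0)\|_{\cB^{1/2}_1}\le\eps,\qquad \|\uA(t)\|_{\dot B^{1/2}_{2,\infty}}\ge\eps^{-1}.
\]
\end{theorem}

The last norm is equivalent to a norm of the magnetic field, so no change of gauge removes the inflation.

One would also like to drop the smallness altogether. In high dimensions this is ruled out by a short deduction from a recent computer-assisted theorem of Cadiot, Ionescu and Palasek \cite{CIP}.

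\begin{proposition}\label{large}
For $n\ge10$ there are data in $C_c^\infty$ for which \eqref{mkg} has no global smooth solution.
\end{proposition}

We do not settle well-posedness in $\cB^1_\infty$ for $n=4$, large data regularity for $5\le n\le9$, or global existence in $\cH^s$ for $n=3$ and $1/2<s\le\sqrt3/2$.

We now describe the proof of Theorem \ref{main}. Following \cite{RT}, we move the interaction of low frequencies of $A$ with high frequencies of $\phi$ into the linear operator, and prove Strichartz estimates for that operator. In \cite{RT} and \cite{KST}, square summability of the data makes the quadratic terms $A_0$ and $\Box\uA$ summable over frequencies, so that they can be treated as errors. For $q=\infty$ this fails, since every frequency may contribute the same amount.

On a time interval of length $T$, however, only about $\log T$ scales matter. We show that each costs a factor $1+O(\eps)$ in the dispersive estimate. The oscillating part of the connection is removed by a product of unitary operators. This is a version of the microlocal gauge of \cite{RT}, built one scale at a time as in \cite{Tao}. What remains is summed in a Dyson series, using an idea of Journ\'e, Soffer and Sogge \cite{JSS}. The loss $T^{C\eps}$ costs us the endpoint Strichartz estimate, which the quadratic terms would need when $n=5$. We avoid that estimate by combining the null structure found in \cite{KM} with a normal form \cite{Sh}.

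Sections \ref{sec:notation}--\ref{sec:difference} prove Theorem \ref{main}. Theorem \ref{three} and Proposition \ref{large} are proved in Sections \ref{sec:three} and \ref{sec:large}, which can be read independently.

\section{Notation}\label{sec:notation}

Until Section \ref{sec:three} we assume $n\ge5$. We fix small constants $0<\eps\ll\eta\ll\delta\ll1$, choosing $\delta$ first in terms of $n$. A constant $C_n$ depends only on $n$, constants $C$ and $c_0>0$ may also depend on $\delta$, and implicit constants may also depend on $\eta$. None depends on $\eps$ or on the time interval $I\ni0$.

The letters $\lambda,\mu,\nu,\theta,\tau$ denote powers of $2$. We use $\hat f(\xi)=\int e^{-ix\cdot\xi}f\,dx$. The Littlewood-Paley projection $P_\lambda$ has a real radial symbol $\varphi(\xi/\lambda)$ supported in $\lambda/2\le|\xi|\le2\lambda$, and $\|f\|_{\dot B^s_{2,q}}$ is the $\ell^q$ norm of $\lambda^s\|P_\lambda f\|_2$. Distributions are always the sums of their dyadic pieces. We recall the standard product estimates
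\begin{equation}\label{product}
\dot B^{s_c}_{2,\infty}\cdot\dot B^{s_c-j}_{2,\infty}\subset\dot B^{s_c-j-1}_{2,\infty},\qquad j=0,1.
\end{equation}
They follow from Bernstein's inequality, and the dyadic sums in them converge geometrically.

Define exponents by
\[
\frac1{r_0}=\frac12-\frac1{n-1},\quad \frac1r=\frac1{r_0}-\delta,\quad \frac1b=\frac1{2n}-\delta,\quad \frac1p=\frac1r+\frac1b,\quad\frac1\rho=\frac12-\frac1b,
\]
and $1/\tilde p=1/2-1/p=1/\rho-1/r$. For $n=5$ one has $r_0=4$ and $(r,b,p,\rho,\tilde p)\approx(4,10,\frac{20}7,\frac52,\frac{20}3)$. In general
\begin{equation}\label{exponents}
\max(2,\tfrac r2)<\rho<p<r_0\le4,\qquad r_0<r<n<\min(b,\tilde p),\qquad \frac{n-1}\rho\ge\frac85,\qquad\frac{2n}r-2\ge\frac14.
\end{equation}

For $f$ of frequency $\sim\lambda$ on $I\times\R^n$ we use the scale-invariant norms
\[
\|f\|_{[q,a]}:=\lambda^{\frac1q+\frac na-1}\|f\|_{L^q_tL^a_x}.
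\]
By Bernstein's inequality, each controls those with the same $q$ and larger $a$. Let $L_\pm:=i\partial_t\mp|\nabla|$. The endpoint Strichartz estimate \cite{KT} states that, at frequency $\sim\lambda$,
\begin{equation}\label{strichartz}
\|u\|_{[\infty,2]}+\|u\|_{[2,r_0]}\les\lambda^{s_c}\|u(0)\|_2+\lambda^{-1}\|L_\pm u\|_{[1,2]}.
\end{equation}

\section{Iteration spaces}\label{sec:spaces}

Set $\phi_\pm:=\frac12(\phi\pm i|\nabla|^{-1}\pi)$ and $\uA_\pm:=\frac12(\uA\pm i|\nabla|^{-1}\partial_t\uA)$. Then $\phi=\phi_++\phi_-$, $i\pi=|\nabla|(\phi_+-\phi_-)$, $\uA=\uA_++\uA_-$ and $\overline{\uA_+}=\uA_-$. The evolution equations become
\begin{equation}\label{half}
\begin{aligned}
L_\pm\phi_\pm&=\tfrac12A_0\phi\pm\tfrac12|\nabla|^{-1}\big(iA_0\pi-2i\uA\cdot\nabla\phi+|\uA|^2\phi\big),\\
L_\pm\uA_\pm&=\mp\tfrac12|\nabla|^{-1}\LP\big(\Im(\phi\nabla\bar\phi)-\uA|\phi|^2\big).
\end{aligned}
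\end{equation}
We call $\phi_\pm$, $\uA_\pm$ and $\overline{\phi_\mp}$ \emph{waves of sign} $\pm$, and write $L$ for the operator $L_\pm$ of the matching sign. Summing over these waves $u$, define
\begin{align*}
c_\lambda&:=\sum_u\big(\|P_\lambda u\|_{[\infty,2]}+\|P_\lambda u\|_{[2,r]}+\lambda^{-1}\|LP_\lambda u\|_{[1,p]}\big),&\|\Phi\|_S&:=\sup_\lambda c_\lambda,\\
\tilde c_\lambda&:=\sum_\nu\min\big((\lambda/\nu)^{1/4},(\nu/\lambda)^5\big)c_\nu,& d_\lambda&:=\sum_u\lambda^{s_c}\|P_\lambda u(0)\|_2 .
\end{align*}
Thus $\tilde c_\lambda$ is a frequency envelope in the sense of \cite{Tao}. If $\sup_t\|\Phi[t]\|_{\cB^{s_c}_\infty}\les1$, then \eqref{product} gives a meaning to every term of \eqref{mkg}, and shows that a solution obeys
\begin{equation}\label{lipschitz}
\|LP_\lambda u\|_{[\infty,2]}\les\lambda .
\end{equation}
In particular $P_\lambda u$ is Lipschitz in time with values in $L^2$.

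\section{Bilinear operators with angular localization}\label{sec:bilinear}

Let $Q_m(g,f)$ be the bilinear Fourier multiplier with symbol $m(\zeta,\xi)$, where $\zeta$ is the frequency of $g$ and $\xi$ that of $f$. Fix $\mu\les1$. Our symbols are supported where
\[
|\zeta|\sim\mu,\qquad|\xi|\sim|\xi+\zeta|\sim1,
\]
and we put $w:=\mu^{-1}\zeta\wedge\xi$. We call $m$ \emph{regular} if $m=a(\zeta/\mu,\xi)$, and of \emph{type} $(\mu,\theta)$, where $\theta\le1$, if $m=a(\zeta/\mu,\xi,w/\theta)$. In both cases $a$ ranges over a bounded subset of $C_c^\infty$. A regular symbol has an integrable kernel, so $Q_m$ obeys H\"older's inequality. ``Regular times $w$'' means a finite sum of regular symbols multiplied by components of $w$. We fix a smooth partition $1=\sum_{\theta\le1}\psi(|w|/\theta)$ of the range $0<|w|\les1$ into pieces $|w|\sim\theta$.

Let $m$ be of type $(\mu,\theta)$. Choose a maximal $\theta$-separated family of lines $\kappa$ through the origin; there are $O(\theta^{1-n})$ of them. Split $m=\sum_\kappa m_\kappa$ smoothly according to the direction of $\xi$. On the support of $m_\kappa$, all of $\zeta$, $\xi$, $\xi+\zeta$ make an angle $O(\theta)$ with $\kappa$. After dividing $\zeta$ by $\mu$ and stretching $\kappa^\perp$ by $\theta^{-1}$, the $m_\kappa$ form a bounded subset of $C_c^\infty$. Hence
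\begin{equation}\label{kernel}
Q_{m_\kappa}(g,f)(x)=\iint K_\kappa(y,z)g(x-y)f(x-z)\,dy\,dz,\qquad\iint(1+\theta|z|)|K_\kappa|\,dy\,dz\les1 .
\end{equation}
Moreover $Q_{m_\kappa}(g,f)=\Pi_\kappa Q_{m_\kappa}(\Pi_\kappa g,\Pi_\kappa f)$. Here $\Pi_\kappa$ is a smooth Fourier cutoff to angle $O(\theta)$ from $\kappa$ and to the relevant frequency, $\sim\mu$ for $g$ and $\sim1$ otherwise. Its symbol is supported in a box of volume $O(\mu^n\theta^{n-1})$ or $O(\theta^{n-1})$ respectively. Interpolating between $a=1,2,\infty$, we have
\begin{equation}\label{caps}
\|\Pi_\kappa f\|_{\ell^{\max(a,a')}_\kappa L^a}\les\|f\|_a .
\end{equation}

\begin{lemma}\label{trilinear}
Let $m$ be regular times $w/|w|^2$. Suppose that $1\le p_1,p_2,p_3\le\infty$ satisfy
\[
\gamma:=\sum_j\frac1{p_j}-1>\frac1{n-1},\qquad\sum_j\min\Big(\frac1{p_j},\frac1{p_j'}\Big)\ge1 .
\]
Then $|\int Q_m(f_1,f_2)f_3\,dx|\les\mu^{n\min(\gamma,1/p_1)}\prod_j\|f_j\|_{p_j}$.
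\end{lemma}

\begin{proof}
The part of $m$ with $|w|\sim\theta$ is $\theta^{-1}$ times a symbol of type $(\mu,\theta)$. Choose $q_j\ge p_j$ with $\sum1/q_j=1$ and $1/p_1-1/q_1=\min(\gamma,1/p_1)$. By \eqref{kernel}, H\"older's inequality with exponents $q_j$, and Bernstein's inequality, this part contributes
\[
\les\theta^{(n-1)\gamma-1}\mu^{n\min(\gamma,1/p_1)}\sum_\kappa\prod_j\|\Pi_\kappa f_j\|_{p_j}.
\]
Sum in $\kappa$ using \eqref{caps} and the second hypothesis, and in $\theta$ using the first.
\end{proof}

Such symbols arise when a null form is divided by a resonance function.

\begin{lemma}\label{resonance}
Let $m$ be regular times $w$. If $\Omega=\pm|\zeta|+|\xi|-|\xi+\zeta|$, then $\mu m/\Omega$ is regular times $w/|w|^2$. If $\Omega=\pm|\zeta|+|\xi|+|\xi+\zeta|$, then the same holds for $m/\Omega$.
\end{lemma}

\begin{proof}
The product of the four functions $\Omega$ is $-4\mu^2|w|^2$. The first two divided by $\mu$, and the last two, are smooth functions of $(\zeta/\mu,\xi)$ with uniform bounds.
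\end{proof}

\section{Reduction to a frequency-localized equation}\label{sec:reduction}

Let $\chi$ be a smooth real radial Fourier multiplier, equal to $1$ for $1/8\le|\xi|\le8$ and supported in $\Sigma:=\{1/16\le|\xi|\le16\}$. The part of the connection that we keep in the equation for $P_1\phi_\pm$ is
\begin{equation}\label{V}
V:=\sum_{\mu\le2^{-10}}\chi\Big(P_\mu A_0\mp i|\nabla|^{-1/2}(P_\mu\uA\cdot\nabla)|\nabla|^{-1/2}\Big)\chi .
\end{equation}
Since $A$ is real and $\dv\uA=0$, the operator $V(t)$ is self-adjoint. At any other frequency $\lambda$ we define $V$ by rescaling.

\begin{proposition}\label{nonlinear}
Let $\Phi$ solve \eqref{mkg} on $I$, with $X:=\|\Phi\|_S\le1$. Then
\begin{gather}
\|P_\lambda A_0\|_{[\infty,2]}+\|P_\lambda A_0\|_{[2,2]}+\|P_\lambda A_0\|_{[1,p]}\les X\tilde c_\lambda,\label{A0}\\
\|LP_\lambda\phi_\pm\|_{[1,p]}+\|LP_\lambda\uA_\pm\|_{[1,\rho]}\les\lambda X\tilde c_\lambda.\label{source}
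\end{gather}
Each of $(L-V)P_\lambda\phi_\pm$ and $LP_\lambda\uA_\pm$ has the form $LB+G$, where $B$ and $G$ have frequencies in $[\lambda/4,4\lambda]$, $B$ is continuous in $L^2$, and
\begin{equation}\label{BG}
\|B\|_{[\infty,2]}+\|B\|_{[2,\rho]}+\lambda^{-1}\|G\|_{[1,2]}\les X\tilde c_\lambda .
\end{equation}
If $\Phi,\Phi'$ are solutions of norm at most $X$ and $c_\nu(\Phi-\Phi')\le Y\nu^\sigma$ for all $\nu$, then the differences of the corresponding quantities obey \eqref{A0}--\eqref{BG} with $\tilde c_\lambda$ replaced by $Y\lambda^\sigma$.
\end{proposition}

\begin{proof}
Consider a quadratic interaction of waves $u_1,u_2$ at frequencies $\nu_1\le\nu_2$, with output at frequency $\lambda$. There are two cases.
\begin{itemize}
\item \emph{Low-high}: $\nu_2\sim\lambda$. We rescale to $\lambda=1$ and put $\mu=\nu_1$. It suffices to obtain a bound $\mu^{c_0}c_{\nu_1}c_{\nu_2}$.
\item \emph{High-high}: $\nu_1\sim\nu_2\gg\lambda$. We rescale to $\nu_2=1$ and put $\mu=\lambda$. It suffices to obtain a bound $\mu^{1/4}c_{\nu_1}c_{\nu_2}$.
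\end{itemize}
We omit the factor $c_{\nu_1}c_{\nu_2}$. In the second case we apply Section \ref{sec:bilinear} after pairing with a test function, which then takes the place of the function of frequency $\mu$.

\smallskip
\emph{Step 1: plain products.} In the low-high case,
\[
\|u_1\|_{L^\infty L^\infty}\les\mu,\quad\|u_1\|_{L^2L^\infty}\les\mu^{1/2},\quad\|u_1\|_{L^2L^b}\les\mu^{n\delta},\quad\mu\|u_1\|_{L^2L^{\tilde p}}\les\mu^{1/2}.
\]
We place $u_2$ in $L^\infty L^2$ or $L^2L^r$. A regular symbol is then acceptable in $[\infty,2]$, $[2,2]$ and $[1,p]$, and $\mu$ times a regular symbol is acceptable in $[1,\rho]$.

In the high-high case the product is bounded in $L^\infty L^1$, in $L^2L^a$ with $1/a=1/2+1/r$, and in $L^1L^{r/2}$. With $\mu^{-2}$ times a regular symbol, the corresponding scale-invariant norms of the output are
\[
O(\mu^{n-3}),\qquad O(\mu^{(n-5)/2+n/r}),\qquad O(\mu^{2n/r-2}).
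\]
These are $O(\mu^{1/4})$, and they control $[\infty,2]$, $[2,2]$ and $[1,\rho]$. This proves \eqref{A0}.

\smallskip
\emph{Step 2: cubic terms.} Take $\lambda=1$, and let $\nu\gtrsim1$ be the highest input frequency. Place that input in $L^\infty L^2$ and the other two in $L^2L^\infty$. After summing the lower frequencies, the $L^1L^2$ norm is $O(\nu^{2-n/2}X^2c_\nu)$. Since $n\ge5$, these terms go into $G$.

\smallskip
\emph{Step 3: terms containing $A_0$.} Take $\lambda=1$. The terms with $P_\nu A_0$, $\nu>2^{-10}$, involve only frequencies $\les\nu$ of $\phi_\pm$. Estimating in $L^2L^2\times L^2L^\infty$ gives $O(\nu^{2-n/2}X^2\tilde c_\nu)$. As $\tilde c_\nu\les\nu^{1/4}\tilde c_1$, these terms go into $G$.

For $\mu\le2^{-10}$, write $\xi'=\xi+\zeta$. After we subtract the corresponding part of $VP_1\phi_\pm$, the function $P_\mu A_0$ acts on $\phi_\pm$ and $\phi_\mp$ with the respective symbols
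\[
\tfrac12\varphi(\xi')\big(1+|\xi|/|\xi'|\big)-\varphi(\xi),\qquad\tfrac12\varphi(\xi')\big(1-|\xi|/|\xi'|\big).
\]
Both are $\mu$ times regular, and $\|P_\mu A_0\|_{L^1L^\infty}\les X^2$. So these terms also go into $G$. The subtracted part is acceptable in \eqref{source}, because $\|P_\mu A_0\|_{L^2L^b}\les\mu^{n\delta}X^2$.

\smallskip
\emph{Step 4: null forms.} The remaining terms are $|\nabla|^{-1}(\uA\cdot\nabla\phi)$ and $|\nabla|^{-1}\LP\Im(\phi\nabla\bar\phi)$. Let $\xi_A$, of size $\nu_A$, be the frequency of the connection, which is an input in the first term and the output in the second. In both terms only the component of the gradient orthogonal to $\xi_A$ contributes. Any two of the three frequencies have the same wedge product up to sign. Hence the symbol is
\begin{equation}\label{null}
\frac{\mu}{\nu_A\lambda}\cdot(\text{regular times }w).
\end{equation}
In the high-high case the prefactor is $O(\mu^{-1})$. In the low-high case it is $O(\mu)$, except when the connection is an input of frequency $\mu\le2^{-10}$. In that case, which occurs only in the equation for $\phi_\pm$, it equals $1$. Together with Steps 1--3 this proves \eqref{source}.

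In the exceptional case we subtract the corresponding part of $VP_1\phi_\pm$. For the input $\phi_\pm$, this replaces the factor $\varphi(\xi')/|\xi'|$ by $\varphi(\xi')/|\xi'|-\varphi(\xi)(|\xi||\xi'|)^{-1/2}$, so the prefactor becomes $\mu$. For the input $\phi_\mp$ it remains $1$.

Let $N(u_1,u_2)$ be any of the resulting terms. Let $\iota_1,\iota_2,\iota$ be the signs of the inputs and the output, and let $B$ be obtained from $N$ by dividing the symbol by $\iota_1|\xi_1|+\iota_2|\xi_2|-\iota|\xi_1+\xi_2|$. Then
\[
N(u_1,u_2)=LB(u_1,u_2)-B(Lu_1,u_2)-B(u_1,Lu_2).
\]
This is immediate for each piece $|w|\sim\theta$, and the pieces can be summed by the bounds below. By Lemma \ref{resonance}, the symbol of $B$ is regular times $w/|w|^2$ in the low-high case; the exceptional term with input $\phi_\mp$ falls under the second part of that lemma. In the high-high case there is an additional factor $O(\mu^{-2})$.

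We apply Lemma \ref{trilinear} and H\"older's inequality in time. The table lists the exponents $(p_1,p_2,p_3)$ and the resulting bounds.
\[
\begin{array}{l|ll|ll}
&\multicolumn{2}{c|}{\text{low-high}}&\multicolumn{2}{c}{\text{high-high}}\\ \hline
\|B(u_1,u_2)\|_{[\infty,2]}&(2,2,2)&\mu&(2,2,2)&\mu^{n-3}\\
\|B(u_1,u_2)\|_{[2,\rho]}&(r,2,\rho')&\mu^{1/2}&(\rho',r,2)&\mu^{n/p+n/\rho-5/2}\\
\lambda^{-1}\|B(Lu_1,u_2)\|_{[1,2]}&(p,2,2)&\mu&(2,p,2)&\mu^{n/p+n/2-3}\\
\lambda^{-1}\|B(u_1,Lu_2)\|_{[1,2]}&(2,p,2)&\mu^{1-n/\tilde p}&(2,2,p)&\mu^{n/p+n/2-3}
\end{array}
\]
Here $\gamma=1/2$ in the first row and $\gamma=1/p$ in the others, so the lemma applies. All the bounds are acceptable by \eqref{exponents}. This proves \eqref{BG}.

Finally, every estimate above is multilinear. Each sum over frequencies $\nu\gtrsim\lambda$ has decay at least $(\lambda/\nu)^{1/4}$, and $0<\sigma<1/4$. The claim about differences follows by changing one factor at a time.
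\end{proof}

\section{The covariant Strichartz estimate}\label{sec:covariant}

\begin{definition}\label{size}
A real connection with $\dv\uA=0$ has \emph{size} $(\eps_\mu)$ if, for each $\mu\le2^{-10}$,
\[
\|P_\mu A_0\|_{[\infty,2]}+\|P_\mu A_0\|_{[2,2]}+\|P_\mu A_0\|_{[1,p]}+\|P_\mu\uA_\pm\|_{[\infty,2]}+\mu^{-1}\|LP_\mu\uA_\pm\|_{[1,\rho]}\les\eps_\mu,
\]
and $LP_\mu\uA_\pm=LB+G$ as in Proposition \ref{nonlinear}, with the left side of \eqref{BG} bounded by $O(\eps_\mu)$.
\end{definition}

\begin{proposition}\label{covariant}
Let $A$ have size $\eps_\mu=\eps$, and let $V$ be given by \eqref{V}. All functions below have Fourier support in $\Sigma$.
\begin{itemize}
\item[(a)] We have $\|u\|_{L^\infty L^2\cap L^2L^r}\les\|u(0)\|_2+\|(L-V)u\|_{L^1L^2}$.
\item[(b)] Suppose that $A'$ also has size $\eps$, that $A-A'$ has size $(Y\mu^\sigma)$, and that $\|z\|_{L^\infty L^2}+\|(L-V')z\|_{L^1L^2}\le1$. Then there is $\tilde z$ with
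\[
\|\tilde z\|_{L^\infty L^2\cap L^2L^r}+\|(L-V)\tilde z-(V-V')z\|_{L^1L^2}\les Y .
\]
\end{itemize}
\end{proposition}

Note that no summability in $\mu$ is assumed. We prove the proposition in Sections \ref{sec:algebra}--\ref{sec:difference}. First we deduce the main theorem from it.

\begin{proof}[Proof of Theorem \ref{main}]
\emph{The a priori bound.} Let $\Phi$ be a solution with $X=\|\Phi\|_S\le\eps$. By Proposition \ref{nonlinear}, the connection and all its dyadic rescalings have size $\eps$. At $\lambda=1$ we have
\begin{equation}\label{corrected}
(L-V)(P_1\phi_\pm-B)=VB+G,\qquad\|VB\|_{L^1L^2}\les\sum_{\mu\le1}\|P_\mu A\|_{L^2L^b}\|B\|_{L^2L^\rho}\les X\|B\|_{L^2L^\rho}.
\end{equation}
Apply Proposition \ref{covariant}(a) to this equation, and \eqref{strichartz} to $P_1\uA_\pm-B$. With \eqref{source}, \eqref{BG} and rescaling, we get $c_\lambda\les d_\lambda+X\tilde c_\lambda$. Convolve this inequality with the kernel in \eqref{envelope} below, which decays more slowly than the one defining $\tilde c_\lambda$. The last term is finite and can be absorbed, so
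\begin{equation}\label{envelope}
c_\lambda\les\sum_\nu\min\big((\lambda/\nu)^{1/8},(\nu/\lambda)^4\big)d_\nu .
\end{equation}
This gives $\|\Phi\|_S\les\|\Phi[0]\|_{\cB^{s_c}_\infty}$, and (i) follows from Young's inequality.

\smallskip
\emph{Regular data.} Let $s\ge s_c+3$. Since $|\xi|^{-2}$ is locally square integrable, $(\phi,\pi)\mapsto A_0$ is bounded from $\cH^s$ to $H^{s+1}$. Thus \eqref{mkg} is a semilinear wave system in $\cH^s$. Picard iteration and the tame product estimates give a local solution, which continues as long as its $\cH^{s_c+3}$ norm stays bounded.

On a compact interval of existence, $c_\lambda\to0$ as $\lambda\to0$ or $\infty$. Hence the $S$ norm on $[-T,T]$ is continuous in $T$, and it is $O(\sup d_\lambda)$ at $T=0$. If the data are much smaller than $\eps$ in $\cB^{s_c}_\infty$, it follows that \eqref{envelope} holds throughout the lifespan.

This bounds the frequencies $\ge1$ in $\cH^{s_c+3}$. It also bounds $A$ and $\phi$ in $\dot B^{s_c}_{2,\infty}\subset L^4+L^\infty$. The nonlinear terms in the evolution equations, before $\LP$ is applied, are therefore $O(\|\Phi[t]\|_{\cH^1})$ in $L^1+L^2$. The inequalities of Bernstein and Gronwall now bound the frequencies $\le1$ in $L^2$ on bounded time intervals. So the solution is global.

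\smallskip
\emph{General data.} Truncate the data to frequencies in $[1/N,N]$. The resulting global solutions obey \eqref{envelope} uniformly in $N$. By \eqref{lipschitz}, their dyadic pieces are uniformly bounded and Lipschitz in $(t,x)$, so a subsequence of each converges locally uniformly. The dyadic expansions of the nonlinear terms converge uniformly in $N$ and involve only integrable kernels. Hence the limit solves \eqref{mkg}, and by lower semicontinuity it obeys \eqref{envelope}.

If the data lie in $\cH^s$ with $s_c\le s\le s_c+3$, the low frequency bounds above also pass to the limit. They show that the part of $\Phi[t]$ below any fixed frequency is continuous in $L^2$. By \eqref{envelope} the high frequency tails are small in $\cH^s$, uniformly in $t$. This proves (ii).

\smallskip
\emph{Differences.} Let $\Phi,\Phi'$ have $S$ norm at most $\eps$ on a compact interval $I$. Put $Y_0:=\|\Phi[0]-\Phi'[0]\|_{\cB^{s_c-\sigma}_\infty}$ and $Y:=\sup_\lambda\lambda^{-\sigma}c_\lambda(\Phi-\Phi')$. If $Y_0$ is finite then so is $Y$. Indeed, \eqref{lipschitz} gives $c_\lambda(\Phi-\Phi')\les\lambda^\sigma Y_0+(\lambda|I|)^{1/2}$ when $\lambda|I|\le1$.

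By Proposition \ref{nonlinear}, $A-A'$ has size $(Y\mu^\sigma)$. Let $z:=P_1\phi'_\pm-B'$ and $v:=P_1\phi_\pm-B-z$. Subtracting the two equations \eqref{corrected} gives
\[
\|(L-V)v-(V-V')z\|_{L^1L^2}\les\eps Y .
\]
Apply Proposition \ref{covariant}(b) to $z$, whose norms are $O(\eps)$, and then apply (a) to $v-\tilde z$. Treat $\uA_\pm-\uA'_\pm$ by \eqref{strichartz}. We obtain $c_1(\Phi-\Phi')\les Y_0+\eps Y$. After rescaling this becomes $Y\les Y_0+\eps Y$, which proves (iii) and uniqueness.
\end{proof}

\section{Interlude: an algebra of operators}\label{sec:algebra}

We begin the proof of Proposition \ref{covariant}. Complex conjugation exchanges the two signs and replaces $A$ by $-A$, so we may take $L=L_+$.

We first modify $|\nabla|$ away from $\Sigma$. Choose a smooth function $h(\xi)=h_0(|\xi|)$ equal to $|\xi|$ for $1/32\le|\xi|\le32$, with $h_0'$ nondecreasing and $h_0'(y)=y$ for small and for large $y$. The derivatives of $h$ of order at least two are bounded, and
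\begin{equation}\label{hessian}
\nabla^2h(\xi)\ge c_0(\mathrm{Id}-\omega\otimes\omega),\qquad\omega=\xi/|\xi|.
\end{equation}
Let $H$ be the multiplier with symbol $h$. From now on $L=i\partial_t-H$, which changes nothing on $\Sigma$. Let $0\le\tilde\chi\le1$ be a smooth compactly supported multiplier equal to $1$ on $\Sigma$.

Let $\cW_0$ be the algebra of bounded operators on $L^2$. Let $\cW_1$ be the Banach algebra of operators
\[
Wf(x)=\int e^{i\zeta\cdot x}f(x-y)\,dM(\zeta,y),
\]
normed by the least total variation of the measure $M$. These are bounded on every $L^q$. For $0<\beta<1$ let $\cW_\beta:=[\cW_0,\cW_1]_\beta$ be the complex interpolation space, and put $q_\beta:=2/(1-\beta)$.

We use two facts about interpolation. First, a multilinear map with bounds $M_0,M_1$ at the endpoints has bound $M_0^{1-\beta}M_1^\beta$ on the complex interpolation spaces \cite[Theorem 4.4.1]{BL}. Thus $\cW_\beta$ is a Banach algebra, and its norm dominates the operator norms on $L^2$, $L^{q_\beta}$ and $L^{q_\beta'}$. Second, the complex space lies between the real interpolation spaces with indices $(\beta,1)$ and $(\beta,\infty)$ \cite[Theorem 4.7.1]{BL}. Estimating the $K$-functional, we see that the spaces $\cW_\beta$ decrease with $\beta$, and that
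\begin{equation}\label{convex}
\|W\|_{\cW_{(1-s)\beta_0+s\beta_1}}\les\|W\|_{\cW_{\beta_0}}^{1-s}\|W\|_{\cW_{\beta_1}}^s,\qquad0<s<1.
\end{equation}
We shall use the three values
\[
\alpha_0:=\frac2{n-1},\qquad\alpha:=\alpha_0+2\delta,\qquad\alpha_1:=\alpha_0+4\delta .
\]
Note that $q_\alpha=r$, $r_0\le2/\alpha_0$ and $p\le2/\alpha_1$.

Operators in $\cW_\alpha$ can be inserted into the free flow without destroying its decay. For the Schr\"odinger flow and potentials with integrable Fourier transform, this observation is due to \cite{JSS}.

\begin{lemma}\label{jss}
For $N\ge0$ and $t_0,\dots,t_N\ge0$ with sum $T$,
\[
\|e^{-it_NH}W_N\cdots e^{-it_1H}W_1e^{-it_0H}\tilde\chi\|_{L^{r'}\to L^r}\les\langle T\rangle^{-1-4\delta}\prod_j\|W_j\|_{\cW_\alpha},
\]
with a constant independent of $N$.
\end{lemma}

\begin{proof}
The $L^2$ bound with $W_j\in\cW_0$ is trivial, and $(n-1)\alpha/2\ge1+4\delta$. By interpolation it suffices to prove the $L^1\to L^\infty$ bound $\langle T\rangle^{-(n-1)/2}$ when each $W_j$ is a modulation composed with a translation. We may assume $T\ge1$. Up to one modulation, one translation and a unimodular constant, the product is then the multiplier $\tilde\chi e^{-iT\Theta}$, where
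\[
\Theta(\xi)=\sum_j\frac{t_j}Th(\xi+\zeta_j)
\]
for some $\zeta_j\in\R^n$. The derivatives of $\Theta$ of order at least two are bounded uniformly. By \eqref{hessian}, $\nabla^2\Theta\ge c_0(\mathrm{Id}-M)$ with $M\geq0$ of trace one. So at each point there is a hyperplane on which $\nabla^2\Theta\ge c_0/2$, and the lower bound $c_0/4$ persists on a ball of fixed radius. Split $\tilde\chi$ into $O(1)$ pieces supported in such balls, and apply stationary phase along the hyperplanes.
\end{proof}

Next we estimate the operators $Q[g]:=Q_m(g,\cdot)$ in these algebras. The following lemma plays the role of the decomposability estimates of \cite{RT}.

\begin{lemma}\label{embedding}
If $m$ is of type $(\mu,\theta)$, $0<\beta<1$ and $1\le a\le2/\beta$, then
\begin{equation}\label{general}
\|Q[g]\|_{\cW_\beta}\les(\mu^n\theta^{n-1})^{1/a}\|\Pi_\kappa g\|_{\ell^{1/\beta}_\kappa L^a}.
\end{equation}
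In particular,
\begin{equation}\label{special}
\|Q[g]\|_{\cW_{\alpha_1}}\les\theta^{11/10}\mu^{n/\rho}\|g\|_\rho,\qquad\|Q[g]\|_{\cW_{\alpha_0}}\les\theta^{3/5}\mu^{n/r_0}\|\Pi_\kappa g\|_{\ell^\rho_\kappa L^{r_0}}.
\end{equation}
\end{lemma}

\begin{proof}
Consider the linear map $(g_\kappa)\mapsto\sum_\kappa Q_{m_\kappa}(g_\kappa,\cdot)$. It is bounded from $\ell^\infty L^\infty$ to $\cW_0$, by \eqref{kernel} and the almost orthogonality in $\kappa$ of both the inputs and the outputs. By \eqref{kernel} again, the $\cW_1$ norm of the image is
\[
\les\sum_\kappa\|\widehat{\Pi_\kappa g_\kappa}\|_1\les(\mu^n\theta^{n-1})^{1/2}\|g_\kappa\|_{\ell^1L^2}.
\]
So the map sends $\ell^{1/\beta}L^{2/\beta}$ to $\cW_\beta$ with norm $O((\mu^n\theta^{n-1})^{\beta/2})$. Taking $g_\kappa=\Pi_\kappa g$ and using Bernstein's inequality gives \eqref{general}.

Passing from $\ell^\rho$ to $\ell^{1/\beta}$ costs $\theta^{-(n-1)(\beta-1/\rho)_+}$. By \eqref{exponents} this is at most $\theta^{-1/2}$ for $\beta=\alpha_1$, and at most $\theta^{-2/5}$ for $\beta=\alpha_0$. Now \eqref{special} follows from \eqref{caps}, since $(n-1)/\rho\ge8/5$ and $(n-1)/r_0\ge1$.
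\end{proof}

We also need to measure spatial localization. Let $\|Z\|_{\cK_\beta}$ be the larger of the norms of $Z:L^{q_\beta}\to L^2$ and $Z:L^2\to L^{q_\beta'}$. Composition on either side with $W\in\cW_\beta$ multiplies this by at most $\|W\|_{\cW_\beta}$. These norms satisfy the analogue of \eqref{convex}, by the Riesz-Thorin theorem. From \eqref{kernel} and H\"older's inequality,
\begin{equation}\label{local}
\|Q[g]\|_{\cK_\beta}\les\theta^{1-n}\|g\|_{2/\beta}.
\end{equation}

\section{Construction of the phase correction}\label{sec:phase}

In \eqref{V}, the field $P_\mu\uA$ acts with the symbol $\chi(\xi)\chi(\xi')(|\xi||\xi'|)^{-1/2}\xi$, where $\xi'=\xi+\zeta$. Since the field is divergence free, we may replace the last factor by its component orthogonal to $\zeta$. The symbol is then regular times $w$.

Insert the cutoff $\psi(|w|/\theta)$ and call the resulting operator $V_{\mu,\theta}$. Define $\Psi_{\mu,\theta}$ by splitting $\uA=\uA_++\uA_-$ and dividing the respective symbols by $\Omega_\pm:=\pm|\zeta|+|\xi|-|\xi'|$. Define $R_{\mu,\theta}$ in the same way, with $L_\pm\uA_\pm$ in place of $\uA_\pm$. By Lemma \ref{resonance},
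\[
V_{\mu,\theta}=\theta Q[P_\mu\uA],\qquad\Psi_{\mu,\theta}=\frac1{\mu\theta}\sum_\pm Q_\pm[P_\mu\uA_\pm],\qquad R_{\mu,\theta}=\frac1{\mu\theta}\sum_\pm Q_\pm[L_\pm P_\mu\uA_\pm],
\]
with symbols of type $(\mu,\theta)$. To include the electric potential, add $\chi(P_\mu A_0)\chi$ to $V_{\mu,1}$ and subtract it from $R_{\mu,1}$. Then $V=\sum V_{\mu,\theta}$, and a comparison of symbols gives
\begin{equation}\label{homological}
[L,\Psi_{\mu,\theta}]=V_{\mu,\theta}+R_{\mu,\theta}.
\end{equation}
Exchanging $\xi$ and $\xi'$ preserves $|w|$ and sends $\Omega_\pm$ to $-\Omega_\mp$. Since $\overline{\uA_+}=\uA_-$, the operator $\Psi_{\mu,\theta}$ is \emph{skew-adjoint}.

We claim that, at every angular scale,
\begin{equation}\label{capstrichartz}
\|\Pi_\kappa P_\mu\uA_\pm\|_{L^2_t\ell^\rho_\kappa L^{r_0}_x}\les\eps\mu^{1/2-n/r_0}.
\end{equation}
Let $B$ be as in Definition \ref{size}. For $B$ the bound follows from \eqref{caps} and Bernstein's inequality. For $P_\mu\uA_\pm-B$ it holds even with $\ell^2_\kappa$, by applying \eqref{strichartz} to each $\kappa$ and square summing.

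Write $\tau:=\mu\theta^2$, which is the smallest size of the resonance functions. Lemma \ref{embedding} and \eqref{capstrichartz} give
\begin{gather}
\tau^{-1}\|V_{\mu,\theta}\|_{L^\infty\cW_{\alpha_1}}+\|\Psi_{\mu,\theta}\|_{L^\infty\cW_{\alpha_1}}+\|R_{\mu,\theta}\|_{L^1\cW_{\alpha_1}}\les\eps\theta^{1/10},\label{b1}\\
\tau^{-1/2}\|V_{\mu,\theta}\|_{L^2\cW_{\alpha_0}}+\tau^{1/2}\|\Psi_{\mu,\theta}\|_{L^2\cW_{\alpha_0}}\les\eps\theta^{3/5}.\label{b2}
\end{gather}
For the terms containing $A_0$ we used \eqref{general} with $\theta=1$ and $a=2$ or $p$.

Let $V_\tau,\Psi_\tau,R_\tau$ be the sums over $\mu\theta^2=\tau$. They obey \eqref{homological}, and also \eqref{b1} and \eqref{b2} with right side $\eps$. Put $V_{<\tau}:=\sum_{\tau'<\tau}V_{\tau'}$. The error left after removing $V_\tau$ will be expressed through
\[
\Gamma_\tau(s):=[V_{<\tau}+sV_\tau,\Psi_\tau]-R_\tau,\qquad0\le s\le1.
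\]

\begin{lemma}\label{errors}
Uniformly in $s$ and in $\tau'\le\tau$,
\[
\|\Gamma_\tau\|_{L^1\cW_{\alpha_1}}\les\eps,\qquad\|\Gamma_\tau\|_{L^1\cK_\alpha}\les\tau^{-C},\qquad\|[\Gamma_\tau,\Psi_{\tau'}]\|_{L^1\cW_\alpha}\les\tau^{c_0}.
\]
\end{lemma}

\begin{proof}
\emph{The first bound.} The term $R_\tau$ is covered by \eqref{b1}. Let $Z$ be the product, in either order, of $V_{\mu',\theta'}$ and $\Psi_{\mu,\theta}$, where $\tau'=\mu'\theta'^2\le\tau=\mu\theta^2$. Put $y:=\theta\theta'\tau'/\tau\le1$. By \eqref{b2},
\[
\|Z\|_{L^1\cW_{\alpha_0}}\les\eps^2y^{1/2}.
\]
On the other hand, \eqref{kernel} writes $Z$ as a superposition, of total mass $O(\mu^{-1}(\theta\theta')^{-n})$, of translations followed by multiplication by $gg'$. Here $g$ is a translate of $P_\mu\uA_\pm$ and $g'$ is a translate of $P_{\mu'}A$. Since $r_0\le4$, both are $O(\eps)$ in $[2,4]$. Also $\|\widehat{gg'}\|_1\les(\mu+\mu')^{n/2}\|g\|_4\|g'\|_4$. Therefore
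\[
\|Z\|_{L^1\cW_1}\les\eps^2(\theta\theta')^{-n}\mu^{-1}(\mu+\mu')^{n/2}(\mu\mu')^{1/2-n/4}\les\eps^2y^{-C_n}.
\]
In the last step we used that the expression depends on $\mu,\mu'$ only through $\mu'/\mu=(\tau'/\tau)(\theta/\theta')^2$. For $\delta$ small, \eqref{convex} gives $\|Z\|_{L^1\cW_{\alpha_1}}\les\eps^2y^{1/4}$. This is summable in $\theta,\theta'$ and $\tau'$.

\smallskip
\emph{The second bound.} Since $\mu,\theta\ge\tau$, \eqref{local} and Bernstein's inequality give
\[
\|R_\tau\|_{L^1\cK_\alpha}+\|\Psi_\tau\|_{L^2\cK_{\alpha_0}}\les\tau^{-C_n}.
\]
By \eqref{b2}, either product of $V_{\tau'}$ and $\Psi_\tau$ is then $O(\tau'^{1/2}\tau^{-C_n})$ in $L^1\cK_{\alpha_0}$. By the representation just used, in which $gg'\in L^1L^2$, it is $O(\tau'^{-C_n})$ in $L^1\cK_1$. Hence it is $O(\tau'^{1/4}\tau^{-C_n})$ in $L^1\cK_\alpha$, and we can sum over $\tau'\le\tau$.

\smallskip
\emph{The third bound.} Let $Q,Q'$ have types $(\mu,\theta)$ and $(\mu',\theta')$, and let $g,g'$ have frequencies $\sim\mu$ and $\sim\mu'$. The commutator of translation by $z$ with multiplication by $g$ has norm $O(\mu|z|\|g\|_\infty)$ on $L^2$. So \eqref{kernel} gives
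\[
\|[Q[g],Q'[g']]\|_{\cW_0}\les(\mu+\mu')(\theta\theta')^{-n}\|g\|_\infty\|g'\|_\infty .
\]
Suppose that $\mu\theta^2\le\tau$ and $\mu'\theta'^2\le\tau$. Consider $(\mu\theta^2)^{-1/2}V_{\mu,\theta}$ or $(\mu\theta^2)^{1/2}\Psi_{\mu,\theta}$ in $L^2\cW_0$, or $R_{\mu,\theta}$ in $L^1\cW_0$. By the last display, the commutator of any of these with $\Psi_{\mu',\theta'}$ has norm $O(\tau(\theta\theta')^{-C})$. By \eqref{b1} and \eqref{b2}, it also has norm $O((\theta\theta')^{1/10})$. A geometric mean of the two bounds is $O((\tau\theta\theta')^{c_0})$. Summing, we obtain
\[
\tau^{-1/2}\|[V_{<\tau}+sV_\tau,\Psi_{\tau'}]\|_{L^2\cW_0}+\tau^{1/2}\|[\Psi_\tau,\Psi_{\tau'}]\|_{L^2\cW_0}+\|[R_\tau,\Psi_{\tau'}]\|_{L^1\cW_0}\les\tau^{c_0}.
\]
The Jacobi identity and \eqref{b2} now show that $[\Gamma_\tau,\Psi_{\tau'}]$ is $O(\tau^{c_0})$ in $L^1\cW_0$. By the first bound and \eqref{b1}, it is $O(1)$ in $L^1\cW_{\alpha_1}$. Since $\alpha<\alpha_1$, \eqref{convex} finishes the proof, with a smaller $c_0$.
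\end{proof}

\section{Decay and Strichartz estimates}\label{sec:decay}

We now prove Proposition \ref{covariant}(a). By \eqref{homological},
\[
\frac d{ds}\,e^{-s\Psi_\tau}(L-V_{<\tau}-sV_\tau)e^{s\Psi_\tau}=-e^{-s\Psi_\tau}\Gamma_\tau(s)e^{s\Psi_\tau}.
\]
Fix a power of two $T\ge2^{10}$. Let $\cG_{<\tau}:=e^{\Psi_{\tau/2}}e^{\Psi_{\tau/4}}\cdots e^{\Psi_{1/T}}$, and let $\cG:=\cG_{<2^{-9}}$ be the full product. Integrating the identity over $0\le s\le1$ for each $\tau$, from the largest to the smallest, gives
\begin{equation}\label{conjugation}
\cG^{-1}(L-V)\cG=L-V_{<1/T}-\sum_{\tau\ge1/T}E_\tau,\qquad E_\tau:=\int_0^1\cG_{<\tau}^{-1}e^{-s\Psi_\tau}\Gamma_\tau(s)e^{s\Psi_\tau}\cG_{<\tau}\,ds .
\end{equation}
Every product of exponentials here is unitary. It has $O(\log T)$ factors, so by \eqref{b1} its $\cW_\alpha$ norm is at most $T^{C\eps}$. Lemma \ref{errors} therefore gives
\begin{equation}\label{E}
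\|E_\tau\|_{L^1\cW_0}\le C\eps,\qquad\|E_\tau\|_{L^1\cK_\alpha}\les T^{C\eps}\tau^{-C},\qquad\|E_\tau\|_{L^1\cW_\alpha}\le C\eps+C\tau^{c_0}T^{C\eps}\log T .
\end{equation}
For the last bound, write $W^{-1}\Gamma W=\Gamma+W^{-1}[\Gamma,W]$. Then expand the commutator by the Leibniz rule and the formula $[\Gamma,e^\Psi]=\int_0^1e^{(1-s)\Psi}[\Gamma,\Psi]e^{s\Psi}\,ds$.

The last bound in \eqref{E} is useful only for small $\tau$. So we split
\[
E^l:=V_{<1/T}+\sum_{1/T\le\tau\le T^{-\eta}}E_\tau,\qquad E^h:=\sum_{\tau>T^{-\eta}}E_\tau,\qquad e(t):=\|E^h(t)\|_{\cW_0}+T^{-C\eta}\|E^h(t)\|_{\cK_\alpha}.
\]
Since $\eps\ll\eta$, \eqref{b1} and \eqref{E} show that on any interval of length at most $T$,
\begin{equation}\label{log}
\int\big(\|E^l(t)\|_{\cW_\alpha}+e(t)\big)\,dt\le C\eps\log T+O(1).
\end{equation}

Let $U$, $U^l$ and $\tilde U$ be the propagators of $L-V$, $L-E^l$ and $L-E^l-E^h$. They commute with $\tilde\chi$, as does $\cG$, because all our perturbations act within $\Sigma$. The propagator $U$ is unitary. We claim that
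\begin{equation}\label{dispersive}
\|U(t,t')\tilde\chi^4\|_{L^{r'}\to L^r}\les\langle t-t'\rangle^{-1-\delta}.
\end{equation}
For $|t-t'|\le2^{10}$ this follows from Bernstein's inequality. Otherwise, taking adjoints if necessary, we may choose $T$ with $T/2<t-t'\le T$. Then $U(t,t')=\cG(t)\tilde U(t,t')\cG(t')^{-1}$, and the outer factors cost $T^{C\eps}$.

Expand $U^l$ in its Dyson series about the free flow. By Lemma \ref{jss}, for $t_1\le t_2$,
\begin{equation}\label{lowflow}
\|U^l(t_2,t_1)\|_{\cW_0}\le M(t_2,t_1),\qquad\|U^l(t_2,t_1)\tilde\chi\|_{L^{r'}\to L^r}\les\langle t_2-t_1\rangle^{-1-4\delta}M(t_2,t_1),
\end{equation}
where $M(t_2,t_1):=\exp\int_{t_1}^{t_2}\|E^l\|_{\cW_\alpha}$. Next expand
\[
\tilde U(t,t')=\sum_{N\ge0}(-i)^N\int_{t'<t_1<\dots<t_N<t}U^l(t,t_N)E^h(t_N)\cdots E^h(t_1)U^l(t_1,t')\,dt_1\cdots dt_N .
\]
As is usual for such series (compare \cite{RS}), we take the decay from the longest of the $N+1$ time gaps, whose length is at least $T/(2N+2)$. On this gap we use the second bound in \eqref{lowflow}. The factors $E^h$ adjacent to it, of which there are at most two, are measured in $\cK_\alpha$. All other factors are measured on $L^2$. At the two ends we use a copy of $\tilde\chi$, which maps $L^{r'}$ to $L^{r'}\cap L^2$ and $L^2+L^r$ to $L^r$.

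The factors $M$ multiply to $M(t,t')$. Hence
\begin{align*}
\|\tilde U(t,t')\tilde\chi^4\|_{L^{r'}\to L^r}&\les T^{-1-4\delta+2C\eta}M(t,t')\sum_{N\ge0}\frac{(N+1)^2}{N!}\Big(\int_{t'}^te\Big)^N\\
&\les T^{-1-4\delta+2C\eta+C\eps},
\end{align*}
by \eqref{log}. Since $\eps\ll\eta\ll\delta$, this proves \eqref{dispersive}.

The right side of \eqref{dispersive} is integrable in time. The $TT^*$ argument and Young's inequality therefore show that $\tilde\chi^2U(\cdot,t')$ maps $L^2$ to $L^2L^r$, uniformly in $t'$. Proposition \ref{covariant}(a) follows from this, unitarity, and Duhamel's formula.

\section{Dependence on the connection}\label{sec:difference}

We prove Proposition \ref{covariant}(b). The construction of Section \ref{sec:phase} is linear in the connection. Applied to $A-A'$, it gives operators $\dot V_\tau,\dot\Psi_\tau,\dot R_\tau$ with $V-V'=\sum_\tau\dot V_\tau$. Since $\mu^\sigma=\tau^\sigma\theta^{-2\sigma}$ and $2\sigma<1/10$, they obey \eqref{b1} and \eqref{b2} with right side $Y\tau^\sigma$.

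Fix $\tau$, and take $T=1/\tau$ in \eqref{conjugation}. Let $\cG,\cG'$ be the products for $A,A'$, and let $E,E'$ be the corresponding sums of errors. By \eqref{E}, \eqref{b2} and unitarity,
\[
\|E\|_{L^1\cW_0}\les|\log\tau|,\qquad\|V_{<\tau}\|_{L^2\cW_0}\les\tau^{1/2},\qquad\|\cG^{\pm1}-1\|_{L^2\cW_0}\le\sum_{\tau'\ge\tau}\|\Psi_{\tau'}\|_{L^2\cW_0}\les\tau^{-1/2},
\]
and likewise with primes. Put $z_\tau:=\cG\dot\Psi_\tau\cG'^{-1}z$. Part (a) bounds $z$ in $L^2L^r$, so
\[
\|z_\tau\|_{L^\infty L^2\cap L^2L^r}\les Y\tau^{\sigma-C\eps}.
\]
From \eqref{homological} and \eqref{conjugation},
\begin{align*}
(L-V)z_\tau={}&\cG\Big(\dot V_\tau+\dot R_\tau-(V_{<\tau}+E)\dot\Psi_\tau+\dot\Psi_\tau(V'_{<\tau}+E')\Big)\cG'^{-1}z\\
&+\cG\dot\Psi_\tau\cG'^{-1}(L-V')z .
\end{align*}
By the bounds above, $\cG\dot V_\tau\cG'^{-1}z-\dot V_\tau z$ and all the other terms are $O(Y\tau^\sigma|\log\tau|)$ in $L^1L^2$. Thus $\tilde z:=\sum_\tau z_\tau$ has the required properties. This completes the proofs of Proposition \ref{covariant} and Theorem \ref{main}.

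\section{Norm inflation in three dimensions}\label{sec:three}

We prove Theorem \ref{three}. A beam of very high frequency carries a charge density that moves rigidly at the speed of light. This source resonates with Maxwell waves travelling in nearly the same direction, which is the mechanism behind the collinear divergence of electrodynamics. We justify the limit of high frequency by a modulated energy argument, in the spirit of \cite{Br}.

Fix a nonzero real $a\in C_c^\infty(\{|x|<1/4\})$. Let $a_+(x):=\eps a(x)$ and $a_-(x):=\eps a(x-e_1)$, and put $q:=a_+^2-a_-^2$. For $N\ge1$ take the data
\[
\phi(0)=N^{-1/2}\big(a_+e^{iNx_1}+a_-e^{-iNx_1}\big),\qquad\pi(0)=-\partial_1\phi(0),\qquad\uA(0)=\partial_t\uA(0)=0 .
\]
Since $\|f\|_{\dot B^{1/2}_{2,1}}^2\les\|f\|_2\|\nabla f\|_2$, they are $O(\eps)$ in $\cB^{1/2}_1$, uniformly in $N$. The supports of $a_\pm$ are disjoint, so $J_0(0)=q$ and $\uJ(0)=-qe_1$. Thus $A_0(0)=-\Delta^{-1}q$ and $\partial_tA_0(0)=\Delta^{-1}\partial_1q$. These are $O(\eps^2)$ in $\cB^{1/2}_1$, because $\int q=0$.

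Smooth finite energy data in three dimensions have global smooth solutions, with persistence of Sobolev regularity \cite{EM}, \cite{KM}. In particular $F$ lies in $C(\R;H^k)$ for all $k$. By finite speed of propagation, $\phi(t)$ has compact support.

Let $\ell:=\partial_t+\partial_1$, and define a current by $J^\infty_0:=q(x-te_1)$ and $\uJ^\infty:=-J_0^\infty e_1$. It is conserved, and as a vector it is parallel to $\ell$.

\begin{lemma}\label{beam}
For fixed $T$, we have $\hat J=\hat J^\infty+O(1/N)$ uniformly for $0\le t\le T$ and $|\xi|\le2$.
\end{lemma}

\begin{proof}
Constants here may depend on $T$. Let $F^\infty$ solve Maxwell's equations with current $J^\infty$ and with $F^\infty(0)=F(0)$. It does not depend on $N$. It lies in $C([0,T];H^k)$ for all $k$, so it is bounded. Put $K:=F-F^\infty$, and let $\mathcal T$ be the sum of the stress-energy tensors of $\phi$ and $K$:
\[
\mathcal T_{\alpha\beta}:=\Re(D_\alpha\phi\overline{D_\beta\phi})+K_{\alpha\gamma}K_\beta{}^\gamma-g_{\alpha\beta}\Big(\tfrac12D^\gamma\phi\overline{D_\gamma\phi}+\tfrac14K_{\gamma\gamma'}K^{\gamma\gamma'}\Big),
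\]
where $g$ is the metric. The usual computation gives
\[
\partial^\alpha\mathcal T_{\alpha\beta}=F_{\beta\gamma}J^\gamma-K_{\beta\gamma}(J-J^\infty)^\gamma=F^\infty_{\beta\gamma}J^\gamma+K_{\beta\gamma}(J^\infty)^\gamma .
\]
Contract with $\ell^\beta$. The last term vanishes by antisymmetry. The vector $\ell^\beta F^\infty_\beta{}^\gamma$ is orthogonal to $\ell$, so it is a combination of $\ell,\partial_2,\partial_3$ with bounded coefficients.

Let $D'\phi:=(D_0\phi+D_1\phi,D_2\phi,D_3\phi)$. The Maxwell energy density dominates the Poynting vector, so
\[
\cE(t):=\int(\mathcal T_{00}+\mathcal T_{01})\,dx\ge\tfrac12\|D'\phi(t)\|_2^2,
\]
with equality at $t=0$. The identity above gives $|\cE'|\les\|\phi\|_2\|D'\phi\|_2$. Also
\[
\frac d{dt}\|\phi\|_2^2=2\Re\int\bar\phi\,(D_0\phi+D_1\phi)\,dx .
\]
Initially $\cE+\|\phi\|_2^2=O(1/N)$, and by Gronwall's inequality this remains true on $[0,T]$. Hence $J_0+J_1$, $J_2$ and $J_3$ are $O(1/N)$ in $L^\infty_tL^1_x$. Charge conservation can be written as
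\[
(\partial_t+\partial_1)J_0=\partial_1(J_0+J_1)+\partial_2J_2+\partial_3J_3 .
\]
It follows that $\hat J_0=e^{-it\xi_1}\hat q+O(1/N)$, and the lemma is proved.
\end{proof}

By Duhamel's formula and Lemma \ref{beam}, as $N\to\infty$ we have, uniformly for $1/2\le|\xi|\le2$,
\[
\hat\uA(T,\xi)\longrightarrow-\hat q(\xi)\Big(e_1-\frac{\xi_1\xi}{|\xi|^2}\Big)\int_0^T\frac{\sin((T-t)|\xi|)}{|\xi|}e^{-it\xi_1}\,dt .
\]
Restrict $\xi$ to a small fixed neighborhood of $e_1$, and put $\omega:=|\xi|-\xi_1$. There $|\hat q|=\eps^2|1-e^{-i\xi_1}|\,|\widehat{a^2}|\sim\eps^2$, and the vector in parentheses has length $\sim\omega^{1/2}$. The integral has modulus $|\sin(T\omega/2)|/(|\xi|\omega)+O(1)$. In polar coordinates about $e_1$, integrating out the azimuthal angle leaves a measure comparable to $d|\xi|\,d\omega$. So for large $T$,
\[
\lim_{N\to\infty}\|P_1\uA(T)\|_2^2\gtrsim\eps^4\Big(\int_0^{c_0}\frac{\sin^2(T\omega/2)}\omega\,d\omega-O(1)\Big)\gtrsim\eps^4\log T .
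\]
Choosing first $T$ and then $N$ large, we make $\|\uA(T)\|_{\dot B^{1/2}_{2,\infty}}$ as large as we wish, while the data remain $O(\eps)$. A dyadic rescaling preserves all these norms and makes $T$ as small as we wish. This proves Theorem \ref{three}.

\section{Large data}\label{sec:large}

We prove Proposition \ref{large}. By \cite[Theorem 1.1]{CIP}, the equation $\partial_t^2u-\Delta u+u^3=0$ has a smooth real solution on $[0,1)\times\R^9$ that is unbounded in the cone $|x|\le1-t$. For $n\ge10$, set $\phi=A_n=u(t,x_1,\dots,x_9)$ and let the other components of $A$ vanish. Then $\dv\uA=0$, $\uA\cdot\nabla\phi=0$ and $J_\alpha=-u^2A_\alpha$. So $(A,\phi)$ solves the Maxwell-Klein-Gordon equations.

Cut off its data outside $|x|\le2$, keeping $\phi(0)$ and $\pi(0)$ real. To keep $\uA(0)$ and $\partial_t\uA(0)$ divergence free, write each as the divergence of an antisymmetric tensor and cut off that tensor.

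Suppose these data had a global smooth solution. Pass to the temporal gauge $A_0=0$ by a gauge transformation that is trivial at $t=0$. In this gauge $(\uA,F,\phi,D\phi)$ solves a semilinear symmetric hyperbolic system with unit speed of propagation. By local uniqueness, $|\phi|=|u|$ in the cone $|x|\le1-t$. This is impossible, since a smooth $\phi$ is bounded there.

\end{document}
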